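\documentclass[12pt]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amssymb,fullpage,hyperref}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\calC}{\mathcal C}
\newcommand{\calK}{\mathcal K}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calX}{\mathcal X}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\rk}{rk}
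\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{hypothesis}{Hypothesis (TS)}
\newtheorem{notationassumptions}[theorem]{Notation and Assumptions}
\numberwithin{equation}{section}

\title[Existential definitions in function fields of characteristic 0]{On existential definitions of integers, constants and valuation rings in function fields of characteristic 0}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a one-variable function field over a field of constants $k$ of characteristic 0. Assuming that Tate--Shafarevich groups of Jacobians over number fields are finite, we prove the following.
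\begin{enumerate}
\item If $K(\sqrt{-1})$ does not contain all algebraic numbers, then $\Z$ is Diophantine over $K$. Hence every c.e.\ set of integers is Diophantine over $K$, and Hilbert's Tenth Problem over $K$ is undecidable.
\item If $k$ is any algebraic extension of $\Q$, then the valuation ring of every prime of $K$ whose residue field is not algebraically closed is Diophantine over $K$.
\item If $k$ is any algebraic extension of $\Q$, then $k$ is Diophantine over $K$.
\end{enumerate}
The field $k$ is not required to be large, or to have a real or $p$-adic embedding.
\end{abstract}

\maketitle

\section{Introduction}
By the work of Martin Davis, Hilary Putnam, Julia Robinson and Yuri Matiyasevich, every computably enumerable set of integers is existentially definable over $\Z$. This theorem, and with it the negative answer to Hilbert's Tenth Problem, passes to any ring in which $\Z$ is existentially definable. We recall the terminology.

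\begin{definition}
Let $R$ be a commutative ring. A subset of $R^n$ is \emph{Diophantine} over $R$ if it is the projection of the set of solutions in $R^{n+m}$ of a finite system of polynomial equations with coefficients in $R$.
\end{definition}

Russell Miller and Alexandra Shlapentokh showed in \cite{MS} that every c.e.\ set of integers has a Diophantine definition, even a single-fold one, over every ring of $\mathcal S$-integers of a function field of characteristic 0. Their theorem places no condition on the constants. Their results on the function field itself are of a different kind. They defined valuation rings existentially, but only for algebraic constant fields that embed into a real or $p$-adic field.

Several of the problems surrounding that paper were settled in 2026. These include the single-fold conjecture over $\Z$ (\cite{Op1}), Hilbert's Tenth Problem over $\Q$ (\cite{Op2}), and the Diophantine definability of $\Z$ in number fields (see \cite{BB}). For global function fields see \cite{PV}. We take up the corresponding problem for function fields of characteristic 0.

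\begin{question}
Over which function fields of characteristic 0 are the integers, the constants and the valuation rings Diophantine?
\end{question}

The known answers depend on special features of the constant field $k$. Jan Denef proved in \cite{Den} that Hilbert's Tenth Problem is undecidable over $k(t)$ when $k$ is formally real. Ki Hang Kim and Fred Roush did the same in \cite{KR} for subfields of $p$-adic fields with $p$ odd. Laurent Moret-Bailly (\cite{MB}) and Kirsten Eisentr\"ager (\cite{Ei}) carried such results over to non-rational function fields, and Jeroen Demeyer (\cite{Dem}) treated a class of valued constant fields. The strongest recent results are those of Karim Johannes Becher, Nicolas Daans and Philip Dittmann (\cite{BDD}) and of Daans (\cite{Da}). In particular, Daans defines valuation rings whenever $k$ is large and $k(\sqrt{-1})$ is not algebraically closed. (A field is \emph{large} if every curve with a smooth rational point over it has infinitely many.) He asks for a unified theory, and he asks whether undecidability holds over $k(t)$ as soon as $k$ omits the algebraic closure of a finitely generated subfield.

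These undecidability proofs give a Diophantine model of $\Z$. To define $\Z$ itself, one also needs a Diophantine set of constants containing it. A large constant field is Diophantine by a theorem of Jochen Koenigsmann (\cite{Ko}), but the case of $\Q$ in $\Q(t)$ is listed as open in \cite{GPP}.

Our results are conditional. They rest on the following case of the Tate--Shafarevich conjecture, and on no other unproved statement.

\begin{hypothesis}
If $J$ is the Jacobian of a curve over a number field $F$, then $\Sha(J/F)$ is finite.
\end{hypothesis}

\noindent
(We have seen a citation of a recent work whose title announces this finiteness for all abelian varieties. We have not been able to consult it, so we keep (TS) as an assumption.)

In Section \ref{sec:const} we show that every function field of characteristic 0 has a Diophantine set of constants containing all of its algebraic numbers (Theorem \ref{thm:const}). In Section \ref{sec:val} we remove the embedding hypotheses from the theorem of Miller and Shlapentokh on valuation rings. All that we ask is that the residue field not be algebraically closed (Theorem \ref{thm:val}). This covers constant fields such as the maximal abelian and the maximal solvable extension of $\Q$. In Section \ref{sec:Z} we show that $\Z$ is Diophantine over every function field $K$ of characteristic 0 such that $K(\sqrt{-1})$ does not contain $\Qbar$ (Theorem \ref{thm:Z}). The resulting undecidability statement is the counterpart in characteristic 0 of the theorem of Eisentr\"ager and Shlapentokh (\cite{ES}) on function fields not containing $\overline{\F}_p$. It does not cover $\C(t)$.

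The method is as follows. Let $\ell$ be an odd prime and let $a$ be a constant that is not an $\ell$-th power modulo a prime $\pp$. To certify that $\ell$ divides $\ord_\pp f$, it is enough to split the symbol algebra $(a,f)$ by an extension of $K$ in which $\pp$ has a factor of degree one. The extension must have bounded degree, while $f$ is arbitrary. We write down explicit curves on which $(a,f)$ becomes everywhere locally trivial, so that the only obstruction left is an element of $\Sha$ of a Jacobian of unbounded dimension. In Sections \ref{sec:curves} and \ref{sec:sha} we kill this element by a constant extension of degree $4\ell$, whatever the dimension. Such an extension could make $a$ an $\ell$-th power and spoil the certificate. We therefore use $\ell^3-1$ curves at once and link the extensions so that at least one of them is harmless (Section \ref{sec:norm}).

Shrinking a Selmer group by twisting until parity forces a rational point is a method due to Peter Swinnerton-Dyer (\cite{SD}). Our use of it is close to that of Harpaz and Skorobogatov in \cite{HS}. The dihedral twists come from Barry Mazur and Karl Rubin (\cite{MR1}), who also applied the finiteness of $\Sha$ to Hilbert's Tenth Problem in \cite{MR2}. The trace sets of Section \ref{sec:val} follow Bjorn Poonen (\cite{Po}); related conditions are used in \cite{BDD,Da}. The set $\calC$ of Section \ref{sec:const} resembles the even-order-poles predicate proposed by Pheidas for $\Q$ (see \cite{KPV}).

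\section{Function Fields, Norms and Symbols}
A function field $K$ will be a finite extension of $k(t)$, where $k$ has characteristic 0 and is algebraically closed in $K$. A prime $\pp$ of $K$ is a place trivial on $k$. Its valuation ring is $V_\pp$ and its completion is $K_\pp$.

Finite unions and intersections of Diophantine sets are Diophantine, and so is the condition $x\ne0$. If $K'/K$ is finite and a set is Diophantine over $K'$, then its intersection with $K$ is Diophantine over $K$, as one sees by writing the variables in a basis.

\begin{notationassumptions}\hfill
\begin{itemize}
\item Let $k_0$ be the field of algebraic numbers in $k$.
\item Let $\ell$ be an odd prime and $\zeta$ a primitive $\ell$-th root of unity.
\item Given $a\ne0$, let $n(y)=y^\ell-a$ and $u(y)=n(y+1)/n(y)$.
\item An element $f$ of a commutative ring $B$ is an \emph{$a$-norm} over $B$ if it is a norm from $B[y]/(n(y))$. If $B$ is a field containing $\zeta$ and $f\neq0$, this says that the symbol algebra $(a,f)$ of degree $\ell$ is split.
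\item For a non-archimedean absolute value, let $\|y\|=\max(1,|y|)$.
\item Let $\Lambda=\{0,\ldots,\ell-1\}^3\setminus\{0\}$. For $\lambda\in\Lambda$ and $b=(b_1,b_2,b_3)$, let $b^\lambda=b_1^{\lambda_1}b_2^{\lambda_2}b_3^{\lambda_3}$.
\end{itemize}
\end{notationassumptions}

\begin{lemma}\label{le:est}
Let $\Omega\ni\zeta$ be a complete non-archimedean field of characteristic 0 in which $a$ is not an $\ell$-th power. Let $\rho=\max(|a|,|a|^{-1})\,|1-\zeta|^{-\ell}$. Then for all $y\in\Omega$,
\[
\rho^{-1}\|y\|^\ell\le|n(y)|\le\rho\|y\|^\ell,\qquad \rho^{-2}\le|u(y)|\le\rho^2 .
\]
\end{lemma}
\begin{proof}
Let $\alpha$ be a root of $n$. By Krasner's Lemma, $|y-\alpha|\ge|1-\zeta||\alpha|$. Hence
\[
|1-\zeta|\max(|y|,|\alpha|)\le|y-\alpha|\le\max(|y|,|\alpha|).
\]
Multiplying over all $\alpha$ gives the first estimate. The second follows because $\|y+1\|=\|y\|$.
\end{proof}

The next device goes back to \cite{Den,KR}.

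\begin{lemma}\label{le:X}
There is a set $\calX\subseteq k$, Diophantine over $K$, with the following property. For every finite set $S$ of prime numbers and every bound, $\calX$ contains infinitely many $c\in\Q$ such that $|c|_p$ exceeds the bound for all $p\in S$.
\end{lemma}
\begin{proof}
Elliptic curves of positive rank over $\Q$ fall into infinitely many geometric isogeny classes. Choose one, $E$, that is not geometrically an isogeny factor of the Jacobian of $K$. Then $E(K)=E(k)$. Let $\calX$ be the set of $x$-coordinates of affine points of $E(K)$. If $P\in E(\Q)$ has infinite order, then the points $m!P$ are distinct and tend to the origin in every $E(\Q_p)$.
\end{proof}

\section{A Family of Curves with Large Monodromy}\label{sec:curves}
\begin{notationassumptions}\label{not:curves}\hfill
\begin{itemize}
\item Let $F$ be a number field containing $\zeta$, and let $a\in F^*$.
\item Let $h\in F(t)$ vanish at $0$, have a pole of order at least $4$ at $\infty$, and have at least one simple zero in $\overline F$.
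\item Let $Y=\Aff^1\times(\Aff^1\setminus\{\text{poles of }h\})$, with coordinates $(x,t)$.
\item Let $U=\{s=(s_0,s_1,s_2)\in\Aff^3: s_1\neq0\}$. For $s\in U$ let $Y_s\subset Y$ be the curve
\begin{equation}\label{eq:curve}
h(t)\,n(x)=s_0+s_1x+s_2t.
\end{equation}
It contains the point $(-s_0/s_1,0)$.
\item For a triple $\sigma$, let $u(\sigma)=(u(\sigma_0),u(\sigma_1),u(\sigma_2))$.
\end{itemize}
\end{notationassumptions}

\begin{lemma}\label{le:family}
The curves $Y_s$ are dense open subsets of the fibers of a flat projective family $(C_s)_{s\in U}$, which is smooth at all points of $C_s\setminus Y_s$. There is a geometrically irreducible hypersurface $\Delta\subset U$ such that $C_s$ is smooth, geometrically irreducible and of genus at least $2$ for $s\notin\Delta$. The general fiber over $\Delta$ has one node and no other singularity.
\end{lemma}
\begin{proof}
Let $D\geq4$ be the degree of the map $h$. The closure of $Y_s$ in $\PP^1\times\PP^1$ has bidegree $(\ell,D)$. Its points outside $Y$ are of two kinds.

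The first are the points $(\alpha,Q)$, where $n(\alpha)=0$ and $Q$ is a pole of $h$. There the equation reads $n(x)=(s_0+s_1x+s_2t)/h(t)$, and the right side vanishes at $Q$. So the curve is smooth at these points and unramified over the $t$-line.

The second are the points $(\infty,t_0)$, where $t_0$ is a zero of $h$, say of order $m$. With $X=1/x$ the equation reads
\[
h(t)=X^{\ell-1}\,\frac{s_1+(s_0+s_2t)X}{1-aX^\ell}.
\]
In suitable analytic coordinates, depending holomorphically on $s$, this is $T_1^m=X_1^{\ell-1}$. So the family is locally a product. Normalizing its total space gives the family $C_s$.

The $Y_s$ are plane sections of the graph of $h(t)n(x)$. Thus the general $C_s$ is irreducible by Bertini's Theorem, and all $C_s$ are connected. A point of the second kind lowers the genus by at most $(\ell-1)m/2$. So the genus is at least $(\ell-1)(D-1)-(\ell-1)D/2\ge2$.

The curve $Y_s$ is singular at $(x,t)$ exactly when
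\begin{equation}\label{eq:dual}
s_1=h(t)n'(x),\qquad s_2=h'(t)n(x),\qquad s_0=h(t)n(x)-s_1x-s_2t .
\end{equation}
Let $\Delta$ be the closure in $U$ of the image of this map. The Jacobian determinant of $(s_1,s_2)$ is $hh''nn''-(h'n')^2$. It is not zero, because $nn''/n'^2$ is a non-constant function of $x$. Moreover
\begin{equation}\label{eq:ds}
ds_0=-x\,ds_1-t\,ds_2 .
\end{equation}
Hence the tangent plane at a general point of $\Delta$ determines $(x,t)$. The corresponding curve has one singular point, and it is a node.
\end{proof}

\begin{lemma}\label{le:mono}
The geometric monodromy group of the family $\sigma\mapsto C_{u(\sigma)}$ on $V=H_1(C_{u(\sigma)},\F_\ell)$ is $\Sp(V)$.
\end{lemma}
\begin{proof}
We work over $\C$ and first treat the family over $U\setminus\Delta$. Fix general $s_1,s_2$ and let $s_0$ vary. We get a Lefschetz fibration $Z\to\Aff^1$, where $Z$ is a smooth surface containing $Y$ as a dense open subset. The group $H_1(Z,\F_\ell)$ is the quotient of $V$ by the span of the vanishing cycles. It is also a quotient of $H_1(Y,\F_\ell)$, which is generated by loops around the finite poles $Q$ of $h$. Such a loop is homologous to the boundary of a small disc about $(\alpha,Q)$ in a fiber. Therefore $H_1(Z,\F_\ell)=0$, and the vanishing cycles span $V$.

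Let $\Gamma$ be the monodromy group, and let $G$ be the normal subgroup generated by the meridians of $\Delta$. These act by the transvections $v\mapsto v\pm\langle v,\delta\rangle\delta$, where $\delta$ is a vanishing cycle. Since $\pi_1(U)=\Z$, the group $\Gamma/G$ is cyclic, say of order $e$. On the \'etale cover $s_1=w^e$ of $U$ the monodromy group is $G$. The preimage of $\Delta$ in this cover is irreducible, by \eqref{eq:dual} and because $h$ has a simple zero. So the transvections above are conjugate in $G$. A non-zero $G$-stable subspace of $V$ is not orthogonal to some $\delta$. It therefore contains that $\delta$, and then all of them. Thus $G$ is irreducible, and $G=\Sp(V)$ by Proposition \ref{ap:ZS}.

The map $\sigma\mapsto u(\sigma)$ is a finite \'etale cover away from finitely many planes $s_i=\text{const}$. The hypersurface $\Delta$ is not such a plane, since $s_1,s_2$ are independent on it and \eqref{eq:ds} holds. So every meridian of $\Delta$ lifts to a loop, and the monodromy group of the pulled-back family still contains $G$.
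\end{proof}

\begin{proposition}\label{prop:curves}
There are $\sigma_\lambda\in F^3$, for $\lambda\in\Lambda$, with $u(\sigma_\lambda)\in U\setminus\Delta$, such that the Jacobians $J_\lambda$ of the curves $C_\lambda=C_{u(\sigma_\lambda)}$ satisfy the following conditions.
\begin{enumerate}
\item The image of $\Gal(\overline F/F)$ on $\bigoplus_\lambda J_\lambda[\ell]$ is $\prod_\lambda\Sp(J_\lambda[\ell])$.
\item For each $\lambda$ there is a prime $\pp_\lambda\nmid2\ell$ of $F$ at which $J_\lambda$ has semistable reduction of toric rank one, while every other $J_\mu$ has good reduction.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $\sigma',\sigma''\in\overline F^3$ lying over a general point of $\Delta$ and over a point of $U\setminus\Delta$, respectively. The node of $C_{u(\sigma')}$ is non-separating, since the vanishing cycles are non-zero. Choose distinct large primes $\pp_\lambda$ that split completely in $F(\sigma',\sigma'')$. Condition (2) holds as soon as $\sigma_\lambda\equiv\sigma'$ and $\sigma_\mu\equiv\sigma''$ for $\mu\ne\lambda$, modulo a prime above $\pp_\lambda$.

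By Lemma \ref{le:mono}, the product of the families has geometric monodromy group $\prod\Sp$. Its arithmetic monodromy group is the same, because $\zeta\in F$. Hilbert's Irreducibility Theorem is compatible with finitely many congruence conditions (\cite{Se}, Chapter 3), so we can also obtain (1).
\end{proof}

\section{Killing Elements of Tate--Shafarevich Groups in Bounded Degree}\label{sec:sha}
This is the only section in which Hypothesis (TS) is used directly.

\begin{proposition}\label{prop:kill}
Assume \textup{(TS)}. Let $F\ni\zeta$ be a number field. For $\lambda\in\Lambda$ let $J_\lambda$ be the Jacobian of a curve of genus at least $2$ with an $F$-rational point, and suppose that conditions \textup{(1)} and \textup{(2)} of Proposition \ref{prop:curves} hold. Let $\xi_\lambda\in\Sha(J_\lambda/F)[\ell]$. Then there are a biquadratic extension $N=F(\sqrt{d_1},\sqrt{d_2})$ and $b_1,b_2,b_3\in N^*$ such that, for every $\lambda$, the class $\xi_\lambda$ vanishes over $N(\sqrt[\ell]{b^\lambda})$.
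\end{proposition}

\subsection{The Field $N$}
Choose $d_1,d_2\in F^*$ generating the square classes of $F_{\pp_\lambda}$ for every $\lambda$. We also require them to be squares at all other primes that divide $2\ell$ or are bad for some $J_\mu$.

\begin{notationassumptions}\hfill
\begin{itemize}
\item Let $F_1=F(\sqrt{d_1})$, and let $\tau$ generate $\Gal(N/F_1)$.
\item Let $\Sigma$ be the set of primes of $N$ lying above a prime of $F$ that divides $2\ell$, ramifies in $N$, or is bad for some $J_\mu$.
\item Let $\mathfrak m$ be a $\tau$-stable modulus supported on $\Sigma$, so large that elements congruent to $1$ modulo $\mathfrak m$ are $\ell$-th powers at all primes of $\Sigma$. Let $R$ be its ray class field.
\item Let $V_\lambda=J_\lambda[\ell]$. Let $N'$ be the compositum of $R$ and all the fields $N(V_\lambda)$.
\end{itemize}
\end{notationassumptions}

The groups $\Sp(V_\lambda)$ are perfect, and the extensions $N/F$ and $R/N$ are abelian. Hence
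\begin{equation}\label{eq:gal}
\Gal(N'/N)=\prod_\lambda\Sp(V_\lambda)\times\Gal(R/N).
\end{equation}

\begin{lemma}\label{le:odd}
The rank of $J_\lambda(N)$ and the dimension of the $\ell$-Selmer group of $J_\lambda$ over $N$ are odd.
\end{lemma}
\begin{proof}
There is one prime of $N$ above $\pp_\lambda$. The reduction there has a split torus of rank one, so the local root number is $-1$. The other bad primes and the infinite places of $F$ split into four places with equal root numbers. Good primes contribute $1$. So the rank is odd by Proposition \ref{ap:DD}(1). By \eqref{eq:gal} we have $J_\lambda(N)[\ell]=0$. The dimension of $\Sha(J_\lambda/N)[\ell]$ is even by (TS) and the Cassels--Tate pairing.
\end{proof}

\subsection{Shrinking the Selmer Groups}
Fix $\lambda$ with $\xi_\lambda\ne0$, and write $J=J_\lambda$ and $V=V_\lambda$. Lift $\xi_\lambda$ to the $\ell$-Selmer group over $F$, and let $\eta\in H^1(N,V)$ be the restriction of the lift. Then $\tau\eta=\eta$. Since $\ell\nmid[N:F]$, the image of $\eta$ in $H^1(N,J)$ is not zero.

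Call a prime $\qq\notin\Sigma$ of $N$ a \emph{$\lambda$-prime} if $\tau\qq\ne\qq$ and its Frobenius has a one-dimensional fixed space $L_\qq$ on $V$ and no non-zero fixed vector on $V_\mu$ for $\mu\ne\lambda$. Then $\tau\qq$ is also a $\lambda$-prime.

For such a prime, $H^1(N_\qq,V_\mu)=0$ when $\mu\neq\lambda$. The group $H^1(N_\qq,V)$ is a plane, and the local Tate pairing is a non-degenerate symmetric form on it. The unramified classes form an isotropic line. The image of $H^1(N_\qq,L_\qq)$ is isotropic too, because the Weil pairing vanishes on $L_\qq$. It contains ramified classes, because $\zeta\in N$. We call it the \emph{transverse line}. As $\ell$ is odd, there are no other isotropic lines.

For a finite $\tau$-stable set $\calQ$ of $\lambda$-primes, let $\Sel(\calQ)\subset H^1(N,V)$ consist of the classes that are transverse at the primes of $\calQ$ and lie in the Kummer image of $J(N_v)$ at all other places $v$. At good primes not dividing $\ell$, this image is the unramified subgroup. Superscripts $\pm$ denote eigenspaces of $\tau$.

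\begin{lemma}\label{le:shrink}
There is a non-empty set $\calQ_\lambda$ as above such that $\Sel(\calQ_\lambda)=\F_\ell\,\eta$.
\end{lemma}
\begin{proof}
We first describe the effect of passing from $\calQ$ to $\calQ'=\calQ\cup\{\qq,\tau\qq\}$. Let $W$ be the group defined like $\Sel(\calQ)$, but with no condition at $\qq$ and $\tau\qq$. All the remaining local conditions are maximal isotropic. By Poitou--Tate duality (\cite{Mi}, Chapter I), the image of $W$ in $H^1(N_\qq,V)\oplus H^1(N_{\tau\qq},V)$ is maximal isotropic. It is stable under $\tau$, which exchanges the summands. So each $W^\pm$ maps onto an isotropic line of $H^1(N_\qq,V)$. For each sign there are two cases.
\begin{itemize}
\item If $\Sel(\calQ)^\pm$ has non-zero localization at $\qq$, the line is the unramified one. Then $\Sel(\calQ')^\pm$ is the kernel of this localization.
\item Otherwise the line is the transverse one. Then $\Sel(\calQ')^\pm$ contains $\Sel(\calQ)^\pm$ with codimension one.
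\end{itemize}

Next we show that the localization, viewed as a linear form on $\Sel(\calQ)$, can be prescribed. Choose $\gamma\in\Sp(V)$ with a one-dimensional fixed space. By \eqref{eq:gal} there is $\psi\in\Gal(\overline N/N)$ acting as $\gamma$ on $V$, as $-1$ on the other $V_\mu$, and trivially on $R$. A central element of $\Gal(N'/N)$ acts on $V$ as $-1$, so $H^1(N'/N,V)=0$. Thus $\Sel(\calQ)$ injects into the group of equivariant homomorphisms $\Gal(\overline N/N')\to V$. Since $V$ is absolutely irreducible, the evaluation map
\[
\Gal(\overline N/N')\longrightarrow\Hom(\Sel(\calQ),V)
\]
is onto. Multiplying $\psi$ by an element of $\Gal(\overline N/N')$, we can make
\[
\Sel(\calQ)\longrightarrow V/(\gamma-1)V,\qquad \eta'\longmapsto\eta'(\psi),
\]
equal to any given linear map. By the Chebotarev Density Theorem, this map is the localization at infinitely many $\lambda$-primes $\qq$ that split completely in $R$. We use only such primes.

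Suppose that $\eta\in\Sel(\calQ)$. Put $p=\dim\Sel(\calQ)^+-1$ and $m=\dim\Sel(\calQ)^-$. Choose the linear form to vanish on $\eta$, to be non-zero on $\Sel(\calQ)^+$ if $p>0$, and to be non-zero on $\Sel(\calQ)^-$ if $m>0$. Then $\eta\in\Sel(\calQ')$. Each of $p,m$ goes down by one if it was positive, and up by one if it was zero. By Lemma \ref{le:odd}, $p+m$ is even for $\calQ=\emptyset$, and it stays even. So $\max(p,m)$ decreases at each step until $p=m=0$.

The final set is not empty. Otherwise $\eta$ would be the Kummer class of a point of $J(N)$, since this group has positive rank, and $\eta$ would vanish in $H^1(N,J)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:kill}}
Put $\calQ_\lambda=\emptyset$ when $\xi_\lambda=0$. The sets $\calQ_\lambda$ are disjoint. From each pair $\{\qq,\tau\qq\}$ choose one prime $\qq$. It splits in $R$, so it has a generator $\pi_\qq\equiv1\bmod\mathfrak m$. For each $\lambda$ choose an index $j(\lambda)$ with $\lambda_{j(\lambda)}\ne0$. Let $b_j$ be the product of the elements $\pi_\qq/\tau\pi_\qq$ over the chosen primes in all the sets $\calQ_\lambda$ with $j(\lambda)=j$.

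Fix $\lambda$ with $\xi_\lambda\neq0$, keep the notation $J,V,\eta$, and let $M=N(\sqrt[\ell]{b^\lambda})$. The extension $M/N$ is split at $\Sigma$, ramified at every prime of $\calQ_\lambda$, and unramified outside $\bigcup_\mu\calQ_\mu$. Since $\tau b^\lambda=1/b^\lambda$, the extension $M/F_1$ is dihedral of degree $2\ell$.

Let $\varepsilon$ and $\varrho$ be as in Proposition \ref{ap:DD}(2). At bad primes and infinite places the decomposition group has order at most $2$. There $\varrho$ restricts to $1\oplus\varepsilon$, so the local root number of $J$ twisted by $1\oplus\varepsilon\oplus\varrho$ is $1$. It is also $1$ at good primes, because this representation has trivial determinant. As $\rk J(N)$ is odd, $\varrho$ occurs in $J(M)\otimes\C$.

Let $\theta$ generate $\Gal(M/N)$, and let $A$ be the kernel of the trace $\Res_{M/N}J\to J$. We have shown that $A(N)$ has positive rank. The endomorphism $1-\theta$ of $A$ is an isogeny. Its kernel is $V$, embedded through $J\subset\Res_{M/N}J$. Choose $P\in A(N)\setminus(1-\theta)A(N)$, and let $\eta'\ne0$ be its class in $H^1(N,V)$. By construction, $\eta'$ vanishes in $H^1(N,\Res_{M/N}J)=H^1(M,J)$.

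We check that $\eta'\in\Sel(\calQ_\lambda)$.
\begin{itemize}
\item A prime $v\in\Sigma$ splits in $M$, so $\eta'$ vanishes in $H^1(N_v,J)$.
\item At primes of $\calQ_\mu$ with $\mu\ne\lambda$, and at infinite places, the local cohomology group is zero.
\item At primes outside $\Sigma$ and the $\calQ_\mu$, the variety $A$ has good reduction, so $\eta'$ is unramified.
\end{itemize}
Finally let $\qq\in\calQ_\lambda$. Modulo $(1-\theta)A(N_\qq)$, the point $P$ is congruent to a point $T$ of $\ell$-power order. The $\ell$-power torsion of $J$ is unramified at $\qq$, while $M_\qq/N_\qq$ is totally ramified. So $T$, viewed in $J(M_\qq)$, is fixed by $\theta$, and $T\in L_\qq$. Consider the Galois-stable subgroup
\[
I=A\cap\Res_{M_\qq/N_\qq}L_\qq\cong L_\qq\otimes(\theta-1)\F_\ell[\theta].
\]
In it $T$ corresponds to $T\otimes(\theta-1)^{\ell-1}$. Since $\ell\ge3$, we have $T\in(1-\theta)I$. So the class of $T$ is represented by a cocycle with values in $I\cap V=L_\qq$, and it is transverse.

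By Lemma \ref{le:shrink}, $\eta$ is a multiple of $\eta'$. Thus $\xi_\lambda$ vanishes over $M$. \qed

\section{A System of Norm Equations}\label{sec:norm}
\begin{definition}
Let $E$ be a field containing $\zeta$ and $a$. A \emph{frame} over $E$ consists of
\begin{itemize}
\item elements $d_1,d_2\in E^*$;
\item units $b_1,b_2,b_3$ of the algebra $N=E[z_1,z_2]/(z_1^2-d_1,\ z_2^2-d_2)$;
\item triples $\sigma_\lambda\in E^3$, for $\lambda\in\Lambda$, none of whose entries is a root of $n$.
\end{itemize}
Put $M_\lambda=N[z]/(z^\ell-b^\lambda)$. Let $E'\supseteq E$ be a field, and let $t,f,h\in E'$ with $fh\ne0$. We say that the frame \emph{solves} $(t,f,h)$ over $E'$ if, for every $\lambda\in\Lambda$, the element $f$ is an $a$-norm over
\[
B_\lambda=(M_\lambda\otimes_EE')[x]\Big/\big(h\,n(x)-u(\sigma_{\lambda,0})-u(\sigma_{\lambda,1})x-u(\sigma_{\lambda,2})t\big).
\]
\end{definition}

Each $B_\lambda$ has a monomial basis of $4\ell^2$ elements over $E'$. In these bases, the definition becomes a fixed finite system of polynomial equations and inequations. The next lemma shows that no frame can spoil all of the equations.

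\begin{lemma}\label{le:pigeon}
Let $E\ni\zeta$ be a complete discretely valued field of residue characteristic 0 in which $a$ is not an $\ell$-th power. For every frame over $E$ there are $\lambda\in\Lambda$ and an $E$-homomorphism from $M_\lambda$ to a finite extension $\Omega$ of $E$, such that the ramification index of $\Omega/E$ is prime to $\ell$ and $a$ is not an $\ell$-th power in $\Omega$.
\end{lemma}
\begin{proof}
Let $\Omega_0$ be a field quotient of $N$. Its degree divides $4$, so $a\notin\Omega_0^{*\ell}$. Consider the linear map $\F_\ell^3\to\Omega_0^*/\Omega_0^{*\ell}$ given by $\lambda\mapsto b^\lambda$. On some plane, the valuation of $b^\lambda$ is divisible by $\ell$. This plane cannot inject into the line spanned by $a$. So it contains $\lambda\ne0$ such that the class of $b^\lambda$ is not a non-trivial power of the class of $a$. Take $\Omega=\Omega_0(\sqrt[\ell]{b^\lambda})$. It is unramified over $\Omega_0$, and $a\notin\Omega^{*\ell}$ by Kummer theory.
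\end{proof}

\begin{proposition}\label{prop:solve}
Assume \textup{(TS)}. Let $F\ni\zeta$ be a number field and let $a,\nu\in F^*$. Let $f,r\in F(t)$ satisfy $f(0)=1$, $r(0)=0$, and $r(Q)=1$ at every finite zero or pole $Q$ of $f$. For $c\in\Q$ put
\begin{equation}\label{eq:h}
g=-\frac{n(r)\,n(t)\,n(ct)}{a^3(1-r)},\qquad h=\nu\,(g-1).
\end{equation}
There is a finite set $S$ of prime numbers with the following property. If $|c|_p$ is sufficiently large for all $p\in S$, and $c$ avoids a finite set, then some frame over $F$ solves $(t,f,h)$ over $F(t)$. The coordinates of the solutions can be taken to be rational functions of degree bounded in terms of $\ell$ and the degrees of $f$ and $r$.
\end{proposition}
\begin{proof}
We have $h\ne0$ for all but finitely many $c$. If $a$ is an $\ell$-th power in $F$, then $f$ is the norm of $(f,1,\ldots,1)$ and any frame will do. Assume that it is not.

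\emph{The curves.} We have $h(0)=0$. Write $g=g_0\cdot(1-c^\ell t^\ell/a)$, where $g_0$ does not depend on $c$. Since $n$ has no root in $F$, the function $n(r)/(1-r)$ does not vanish at $\infty$. So $g_0$ has a pole of order at least $\ell$ there, and for $c\ne0$ the function $h$ has a pole of order at least $2\ell$. Further,
\[
g-1=\frac{t^\ell g_0}{a}\,(\varphi-c^\ell),\qquad\text{where }\ \varphi=\frac{a(g_0-1)}{t^\ell g_0}.
\]
The function $\varphi$ is non-zero and vanishes at $\infty$, so it is not constant. Hence $h$ has a simple zero for all but finitely many $c$, and Notation and Assumptions \ref{not:curves} apply. Take $\sigma_\lambda$ and $C_\lambda$ from Proposition \ref{prop:curves}, and consider the class $\beta=(a,f)$ in $\Br F(C_\lambda)$.

\emph{The class $\beta$ is unramified.} Take a closed point of $C_\lambda$ above a zero or pole $Q$ of $f$. It is enough to show that its residue field contains a root of $n$. Suppose not. If $Q$ is finite, then $n(r)n(t)n(ct)$ is non-zero at $Q$, while $1-r$ vanishes. So $h$ has a pole at $Q$, as it also does if $Q=\infty$. But $n(x)=0$ at all points above poles of $h$, a contradiction.

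\emph{The class $\beta$ is locally trivial.} The field $F$ has no real places. Let $w$ be a finite place and $\Omega/F_w$ a finite extension. Let $(x,t)\in\Omega^2$ satisfy \eqref{eq:curve} with $s=u(\sigma_\lambda)$, and assume that $f$, $r$ and $g$ are defined at $t$ and $f(t)\neq0$. We show that $(a,f(t))$ is split over $\Omega$. We may assume that $a$ is not an $\ell$-th power in $\Omega$. By Lemma \ref{le:est}, Equation \eqref{eq:curve} gives $|h(t)|\le\rho^3\|t\|$. Applying the same lemma to \eqref{eq:h}, we obtain
\begin{equation}\label{eq:ineq}
\|r(t)\|^\ell\,\|t\|^{\ell-1}\,\|ct\|^\ell\le\kappa_w\,|1-r(t)|,\qquad \kappa_w=\rho^3|a|^3\max(1,\rho^3/|\nu|).
\end{equation}
Note that $|1-r(t)|\le\|r(t)\|$, and that $\kappa_w$ does not depend on $c$, $\sigma_\lambda$ or $\Omega$.

Choose $S$ so that the following hold for all $w$ not above $S$. First, $|a|=|\ell|=|\nu|=1$, so that $\kappa_w=1$. Second, if $t\in\overline F_w$ has $|t|\le1$ and $|f(t)|\ne1$, then $|1-r(t)|<1$. The second condition excludes only finitely many $w$, because $1-r$ vanishes at the finite zeros and poles of $f$.

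If $w$ is not above $S$, then \eqref{eq:ineq} forces $|t|\le1$ and $|1-r(t)|=1$. So $f(t)$ is a unit, and it is a norm from the unramified extension $\Omega(\sqrt[\ell]a)$. If $w$ is above $S$, then $|t|\le\kappa_w^{1/\ell}/|c|$. When $|c|$ is large, $f(t)$ is so close to $f(0)=1$ that it is an $\ell$-th power in $\Omega$.

The class $\beta$ vanishes at the rational point above $t=0$. By Proposition \ref{ap:Br}, it therefore corresponds to an element $\xi_\lambda\in\Sha(J_\lambda/F)[\ell]$. Proposition \ref{prop:kill} now supplies $d_1,d_2,b_1,b_2,b_3$. For every field factor $M$ of $M_\lambda$, the class $\beta$ vanishes over $M(C_\lambda)$. These function fields are the factors of $B_\lambda$, so the frame solves $(t,f,h)$.

\emph{The degree bound.} We may assume that $L=M(\sqrt[\ell]a)$ differs from $M$. Let $\theta$ generate $\Gal(L/M)$, and let $f$ be the norm of $\phi\in L(C_\lambda)$. Then $\dv f$ is the norm of a divisor $Z$ whose positive and negative parts have degrees no larger than those of $\dv f$. The divisor $\dv\phi-Z$ has norm zero, so it equals $(1-\theta)Z'$ for some divisor $Z'$. Let $P_0$ be the rational point. By the Riemann--Roch Theorem, $Z'=Z''+mP_0+\dv\psi$, where $Z''$ is effective of degree equal to the genus. The function $\phi'=\phi\cdot\theta(\psi)/\psi$ has norm $f$ and divisor $Z+(1-\theta)Z''$. So its degree is bounded. Its coordinates in the basis $1,x,\ldots,x^{\ell-1}$ over $L(t)$ are given by Cramer's Rule in terms of the traces of the functions $\phi'x^i$ and $x^{i+j}$, and hence have bounded degree. Since $[L:F]\le4\ell^2$, the same is true over $F(t)$.
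\end{proof}

\section{Defining the Constants}\label{sec:const}
\begin{theorem}\label{thm:const}
Assume \textup{(TS)}. Every function field $K$ of characteristic 0 has a Diophantine subset $\calK$ with $k_0\subseteq\calK\subseteq k$. In particular, if $k$ is algebraic over $\Q$, then $k$ is Diophantine over $K$.
\end{theorem}

We take $\ell=3$, and we may assume that $\zeta\in K$. In this section $a$ is the variable being tested.

\begin{lemma}\label{le:cubes}
Assume \textup{(TS)}. There is a Diophantine set $\calC$ with $k_0\subseteq\calC\subseteq K$ such that $3$ divides $\ord_\pp a$ for every non-zero $a\in\calC$ and every prime $\pp$ of $K$.
\end{lemma}
\begin{proof}
Let $T$ be an indeterminate over $K$. For $a\in K\setminus\{0,-1\}$ and $c\in\calX$, put
\[
f=1+T,\qquad r=-T,\qquad \nu=\Big(\frac{a}{(1+a)^2}\Big)^{21},
\]
and define $g,h\in K(T)$ by \eqref{eq:h}, with $T$ in place of $t$. Let $\calC$ consist of $0$, $-1$, and those $a$ for which there are $c\in\calX$ and a frame over $K$ that solves $(T,f,h)$ over $K(T)$ within the degree bound of Proposition \ref{prop:solve}. That bound is an absolute constant here. Comparing coefficients of $T$ shows that $\calC$ is Diophantine over $K$. It contains $k_0$, by Proposition \ref{prop:solve} with $F=\Q(\zeta,a)$ and by Lemma \ref{le:X}.

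Suppose that $a\in\calC$ is non-zero and $3\nmid\ord_\pp a$. Apply Lemma \ref{le:pigeon} to $K_\pp$ to obtain $\lambda$ and $\Omega$. Let $\Omega'$ be the completion of $\Omega(T)$ for the Gauss norm. The valuation of $a$ in $\Omega'$ is prime to $3$. In Lemma \ref{le:est} we have $\rho=\max(|a|,|a|^{-1})>1$. Then $|\nu|=\rho^{-21}$. Since $c$ is a constant, $|g|\le\rho^6$, and so $|h|\le\rho^{-15}$.

Let $s=u(\sigma_\lambda)$ and $x_0=-(s_0+s_2T)/s_1$, so that $|x_0|\le\rho^4$. With $x=x_0+y$, the equation defining $B_\lambda$ becomes
\[
y=\frac{h}{s_1}\,n(x_0+y).
\]
The coefficients on the right have absolute value at most $\rho^{-15}\rho^2\rho^{12}<1$. By Hensel's Lemma there is a root in $\Omega'$, and hence a homomorphism $B_\lambda\to\Omega'$. So $1+T$ is a norm from the totally ramified cubic extension $\Omega'(\sqrt[3]a)$. A unit that is such a norm has a cube as its residue. But the residue field of $\Omega'$ is a field of rational functions in $T$, and $1+T$ is not a cube in it.
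\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:const}]
Let $g_K$ be the genus of $K$, and let
\[
\calK=\{y\in K:\ y+i\in\calC\ \text{ for } i=0,\ldots,3g_K+2\}.
\]
This set contains $k_0$. Suppose that $y\in\calK$ is non-constant, of degree $D$. Then $3g_K+3$ fibers of $y$ have all their multiplicities divisible by $3$. The Riemann--Hurwitz formula gives
\[
2g_K-2\ \ge\ -2D+(3g_K+3)\cdot\tfrac23D\ =\ 2g_KD,
\]
which is impossible.
\end{proof}

\section{Defining Valuation Rings}\label{sec:val}
\begin{theorem}\label{thm:val}
Assume \textup{(TS)}. Let $K$ be a function field whose constant field is algebraic over $\Q$. Let $\pp$ be a prime of $K$ whose residue field is not algebraically closed. Then $V_\pp$ is Diophantine over $K$.
\end{theorem}

We deduce this from a statement valid for arbitrary constant fields. As usual, $k_0[t]_{(t)}$ is the ring of rational functions over $k_0$ without a pole at $0$.

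\begin{theorem}\label{thm:rel}
Assume \textup{(TS)}. Let $\pp$ be a prime of a function field $K$, and let $k_\pp$ be the field of algebraic numbers in its residue field. Suppose that $k_\pp(\sqrt{-1})\ne\Qbar$, and let $\ord_\pp t=1$. Then there is a Diophantine set $\calO$ with $k_0[t]_{(t)}\subseteq\calO\subseteq V_\pp$.
\end{theorem}

The first step is to produce the function $r$ of Proposition \ref{prop:solve} in a form that visibly vanishes at $\pp$.

\begin{lemma}\label{le:interp}
Let $F\ni\zeta$ be a number field, let $a\in F^*$, and let $\mathcal D$ be the symbol algebra $(a,t)$ over $F(t)$. Given finitely many closed points $Q\ne0$ of $\Aff^1_F$, there are $c_1\in\calX\cap\Q$ and $y_1,y_2\in\mathcal D$ of reduced norm $1$ such that
\begin{equation}\label{eq:r}
r=c_1t\,(\Trd y_1-\Trd y_2)
\end{equation}
takes the value $1$ at each $Q$.
\end{lemma}
\begin{proof}
Let $\mathcal D_Q=(a,t(Q))$, an algebra over the number field $F(Q)$. We first find $y_{1,Q},y_{2,Q}\in\mathcal D_Q$ of reduced norm $1$ whose reduced traces differ by $e_Q=1/(c_1t(Q))$. If $\mathcal D_Q$ is split, this is possible for any $c_1\neq0$.

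Otherwise $\mathcal D_Q$ is a division algebra of prime degree. Choose a non-central $y_{2,Q}$ of reduced norm $1$. Its reduced characteristic polynomial $m(X)$ is irreducible at each of the finitely many places where $\mathcal D_Q$ ramifies. By Lemma \ref{le:X}, we can choose one $c_1$ making $e_Q$ small at these places for all $Q$. Then $m(X)-e_QX^{\ell-1}$ is still irreducible there. By the Albert--Brauer--Hasse--Noether Theorem, it has a root $y_{1,Q}$ in $\mathcal D_Q$.

By Wang's Theorem (\cite{Wa}), each $y_{i,Q}$ is a product of commutators in $\mathcal D_Q^*$. Using the Chinese Remainder Theorem, lift the entries of these commutators to $\mathcal D$, simultaneously for all $Q$. The resulting products $y_i$ have reduced norm $1$ and specialize to $y_{i,Q}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rel}}
Let $k_1$ be a finite extension of $k_\pp$. The constant extension $Kk_1$ has a prime above $\pp$ at which $t$ has order $1$, and whose residue field has $k_1$ as its field of algebraic numbers. It is enough to prove the theorem for this prime. So we may assume that $k_0=k_\pp$, and we may enlarge this field by a finite extension.

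Suppose that all finite extensions of $k_0$ have $2$-power degree. Then $k_0$ is large (\cite{Ja}), and the theorem is the result of Daans quoted in Proposition \ref{ap:Daans}.

Otherwise, for some odd prime $\ell$, there is a finite Galois extension of $k_0$ that contains $\zeta$ and has an automorphism of order $\ell$. Passing to the fixed field of this automorphism, we may assume that $\zeta\in k_0$ and that some $a\in k_0$ is not an $\ell$-th power in $k_0$. Then $a$ is not an $\ell$-th power in $K_\pp$.

Let $\calN$ be the set of $f\in K^*$ for which there exist
\begin{itemize}
\item $c,c_1\in\calX$;
\item $y_1,y_2$ of reduced norm $1$ in the algebra $(a,t)$ over $K$;
\item a frame over $K$ that solves $(t,f,h)$ over $K$, where $r$ is given by \eqref{eq:r} and $h$ by \eqref{eq:h} with $\nu=1$.
\end{itemize}
This set is Diophantine over $K$.

Over $K_\pp$ the algebra $(a,t)$ is a division algebra. Its elements of reduced norm $1$ are integral, and so have integral traces. Hence \eqref{eq:r} always gives $\ord_\pp r>0$, and consequently $\ord_\pp h>0$.

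Let $f\in k_0(t)$ with $f(0)=1$. Choose a number field $F\subseteq k_0$ containing $\zeta$, $a$ and the coefficients of $f$. Apply Lemma \ref{le:interp} to the finite zeros and poles of $f$. We have just seen that $r(0)=0$. So $f\in\calN$, by Proposition \ref{prop:solve} and Lemma \ref{le:X}.

Now let $f$ be any element of $\calN$. Take $\lambda$ and $\Omega$ from Lemma \ref{le:pigeon}, applied to $K_\pp$. By Lemma \ref{le:est} with $\rho=1$, the entries of $u(\sigma_\lambda)$ are units. Thus the polynomial defining $B_\lambda$ has integral coefficients, and its reduction has degree one. It has a root in $\Omega$ by Hensel's Lemma. So $f$ is a norm from the unramified extension $\Omega(\sqrt[\ell]a)$ of degree $\ell$. The ramification index of $\Omega/K_\pp$ is prime to $\ell$, so $\ell$ divides $\ord_\pp f$.

Finally, let $\calO=\{y\in K:1+ty^\ell\in\calN\}$. This set contains $k_0[t]_{(t)}$. If $\ord_\pp y<0$, then $\ord_\pp(1+ty^\ell)\equiv1\bmod\ell$, so $y\notin\calO$. \qed

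\subsection{Proof of Theorem \ref{thm:val}}
If the residue field is real closed, the statement is Theorem 6.2 of \cite{MS}, which treats all residue fields embeddable into $\mathbb R$. Otherwise Theorem \ref{thm:rel} applies, with $k_0=k$.

Let $\ord_\pp t=1$, and let $R_t$ be the intersection of the valuation rings of the zeros of $t$. This ring is the integral closure of $k[t]_{(t)}$ in $K$, so it is generated as a module by finitely many elements $\omega_i$. The Diophantine set $\sum_i\omega_i\calO$ lies between $R_t$ and $V_\pp$.

Choose $t'$ with $\ord_\pp t'=1$, having no other zero in common with $t$. Let $y\in V_\pp$. By the Weak Approximation Theorem there is $y'\in R_{t'}$ such that $y-y'$ is integral at the zeros of $t$. So $V_\pp=R_t+R_{t'}$. Therefore $V_\pp$ is the sum of the Diophantine sets attached to $t$ and $t'$. \qed

\section{Diophantine Definitions of C.E.\ Sets of Integers}\label{sec:Z}
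\begin{theorem}\label{thm:Z}
Assume \textup{(TS)}. Let $K$ be a function field of characteristic 0 such that $K(\sqrt{-1})$ does not contain $\Qbar$. Then $\Z$ is Diophantine over $K$.
\end{theorem}
\begin{proof}
Let $T$, $\mathcal E$ and $(x_m,y_m)$ be as in Proposition \ref{ap:MB}. Let $\pp$ be a simple pole of $T$, and put $t=1/T$. The field $k_\pp$ is a finite extension of $k_0$, and $k_0(\sqrt{-1})\ne\Qbar$. By the Artin--Schreier Theorem, $k_\pp(\sqrt{-1})\ne\Qbar$. Take $\calO$ from Theorem \ref{thm:rel} and $\calK$ from Theorem \ref{thm:const}.

Consider the set of $z\in\calK$ for which there is an affine point $(x,y)\in2\mathcal E(K)$ with
\[
\frac{x}{Ty}-z\in t\,\calO .
\]
This set is Diophantine. If $z$ belongs to it, then $(x,y)=(x_m,y_m)$ for some even $m\ne0$. The constant $z-m$ then vanishes at $\pp$, so $z=m$. Conversely, every even $m\ne0$ belongs to the set, because $x_m/(Ty_m)-m\in t\,\Q[t]_{(t)}$. So $2\Z\setminus\{0\}$ is Diophantine, and hence so is $\Z$.
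\end{proof}

\begin{corollary}
Assume \textup{(TS)}. Let $K$ be a finitely generated transcendental extension of any field of characteristic 0, and suppose that $K(\sqrt{-1})$ does not contain $\Qbar$. Then every c.e.\ subset of $\Z^n$ is Diophantine over $K$. Hilbert's Tenth Problem over $K$ is undecidable for equations with coefficients in a suitable finitely generated subring.
\end{corollary}
\begin{proof}
Such a field is a one-variable function field over a subfield. Combine Theorem \ref{thm:Z} with the theorem of Davis, Putnam, Robinson and Matiyasevich.
\end{proof}

\section{Appendix}
We state here, in the form in which they are used, the less elementary results quoted above.

\subsection{Transvections and Brauer Groups}
\begin{proposition}[\cite{ZS}]\label{ap:ZS}
Let $V$ be a symplectic space of dimension at least $4$ over $\F_\ell$, with $\ell$ an odd prime. An irreducible subgroup of $\Sp(V)$ generated by transvections is equal to $\Sp(V)$.
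\end{proposition}

\begin{proposition}\label{ap:Br}
Let $C$ be a smooth projective geometrically irreducible curve over a field $E$ of characteristic 0, with Jacobian $J$ and a rational point $P_0$.
\begin{enumerate}
\item The group of classes in $\Br C$ vanishing at $P_0$ is isomorphic to $H^1(E,J)$, compatibly with extensions of $E$.
\item If $E$ is a $p$-adic field, then a class in $\Br C$ that vanishes at all but finitely many closed points is zero.
\end{enumerate}
\end{proposition}
Part (1) comes from the Hochschild--Serre spectral sequence. Part (2) follows from Lichtenbaum's duality between $\Br C$ and $\operatorname{Pic}C$ (\cite{Li}), since every divisor can be moved off a finite set.

\subsection{Parity of Ranks}
Below, $w$ denotes the global root number.

\begin{proposition}[Tim and Vladimir Dokchitser]\label{ap:DD}
Assume \textup{(TS)}. Let $J$ be the Jacobian of a curve with a rational point over a number field $F$.
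\begin{enumerate}
\item Let $N/F$ be biquadratic. Suppose that the primes above $2$ and the primes of non-semistable reduction split completely in $N$. Then $(-1)^{\rk J(N)}=w(J/N)$.
\item Let $M/F$ be dihedral of degree $2\ell$, with cyclic decomposition groups at the primes of bad reduction. Let $\varepsilon$ be the quadratic character of $\Gal(M/F)$, and let $\varrho$ be an irreducible representation of dimension $2$. Let $m$ be the sum of the multiplicities of $1$, $\varepsilon$ and $\varrho$ in $J(M)\otimes\C$. Then $(-1)^m=w(J/F,1\oplus\varepsilon\oplus\varrho)$.
\end{enumerate}
\end{proposition}
Both parts are cases of Theorem 1.6(b) of \cite{DD}. That theorem concerns $p^\infty$-Selmer ranks, which equal Mordell--Weil ranks under (TS). For (1) take $p=2$ and the relation $\{1\}-C_2^a-C_2^b-C_2^c+2(C_2\times C_2)$; each of the four characters has regulator constant $2$ modulo squares. For (2) take $p=\ell$ and see Example 1.9 of that paper.

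\subsection{Function Fields}
\begin{proposition}[\cite{Da}, Theorem 4.3]\label{ap:Daans}
Let $K$ be a function field such that $k_0$ is large and $k_0(\sqrt{-1})\ne\Qbar$. If $\ord_\pp t=1$, then there is a Diophantine set $\calO$ with $k_0[t]_{(t)}\subseteq\calO\subseteq V_\pp$.
\end{proposition}

\begin{proposition}\label{ap:MB}
Let $y^2=P(x)$ be an elliptic curve over $\Q$ without complex multiplication, where $P$ is a monic cubic and $P(0)\ne0$. Every function field $K$ of characteristic 0 has an element $T$ with a simple pole such that the curve $\mathcal E:P(T)y^2=P(x)$ has the following properties.
\begin{enumerate}
\item The group $\mathcal E(K)$ is generated by its $2$-torsion and by the point $(T,1)$, which has infinite order.
\item If $m\ne0$ and $(x_m,y_m)=m(T,1)$, then $x_m/(Ty_m)\in\Q(T)$ takes the value $m$ at $T=\infty$.
\end{enumerate}
\end{proposition}
Over $k(T)$ these are Lemmas 3.1 and 3.2 of \cite{Den}. The existence of such a $T$ with $\mathcal E(K)=\mathcal E(k(T))$ is Theorem 1.8 of \cite{MB}, applied to an admissible function (\cite{MB}, 2.3.1).

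\end{document}
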